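\documentclass[11pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\let\phi\varphi
\let\epsilon\varepsilon
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\bignorm}[1]{\bigl\Vert#1\bigr\Vert}
\newcommand{\Bignorm}[1]{\Bigl\Vert#1\Bigr\Vert}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathcal R}
\newcommand{\Z}{\mathcal Z}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rc}{rc}
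\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[isomorphic rigidity of noncommutative $L^p$-spaces]{from isomorphisms to separating maps: rigidity of noncommutative $L^p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1\leq p\neq 2<\infty$, let $\M,\N$ be ${\rm II}_1$ factors and assume that $\M$ has a regular diffuse hyperfinite subalgebra $\Q$. Suppose that the Banach space $L^p(\M)$ is isomorphic to a subspace of $L^p(\N)$, complemented if $p<2$. We prove that $\Q$ then embeds into an amplification of $\N$ or of $\N^{op}$, in such a way that any given countable group of normalizers of $\Q$ acts by inner automorphisms. When $\M=\Q\rtimes\F_n$, the factor $\M$ itself embeds, so that an arbitrary isomorphic embedding can be replaced by a separating one. We deduce the classification, up to isomorphism and up to complete isomorphism, of the $L^p$-spaces of the McDuff factors of this form. We also show that, for a free ergodic probability measure preserving action, $L^p(L^\infty(X)\rtimes\Gamma)$ is isomorphic to the $L^p$-space of the hyperfinite factor if and only if $\Gamma$ is amenable, and that separable ${\rm II}_1$ factors yield continuum many isomorphism classes of $L^p$-spaces.
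\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
We study how much of a ${\rm II}_1$ factor $\M$ can be recovered from the Banach space $L^p(\M)$, $1\leq p\neq2<\infty$. For maps which preserve orthogonality the answer is known. A bounded map $T\colon L^p(\M)\to L^p(\N)$ is separating if $T(x)^*T(y)=T(x)T(y)^*=0$ whenever $x^*y=xy^*=0$. By \cite{LMZ,HRW}, which extend Yeadon's theorem on isometries \cite{Y}, these are exactly the maps with a Yeadon type factorization
$$
T(x)=wBJ(x),\qquad (x\in\M),
$$
where $J\colon\M\to\N$ is a normal Jordan homomorphism, $B$ is a positive operator commuting with its range and $w$ is a partial isometry. The factorization is called direct if $J$ is multiplicative. Le Merdy and Zadeh \cite{LMZ3} proved that a bijective separating map splits into a direct and an anti-direct part, and that complete boundedness confines the second part to a subhomogeneous summand. For ${\rm II}_1$ factors, a separating isomorphism therefore identifies $\M$ with $\N$ or with the opposite algebra $\N^{op}$, and a completely bounded one identifies $\M$ with $\N$.

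Much less is known about arbitrary isomorphisms. The hyperfinite semifinite case was settled by Haagerup, Rosenthal and Sukochev \cite{HRS}. Recently Huang and Sukochev \cite{HS} separated type III algebras from semifinite ones, and Gao, Huang and Zhu \cite{GHZ} related embeddings between $L^p$-spaces of hyperfinite type III algebras to their flows of weights. Some non-hyperfinite finite algebras can be told apart from the hyperfinite factor $\R$ by approximation properties, at the Banach space level for large $p$ \cite{JR} and at the operator space level \cite{LS,dLS}. We know of no earlier result which turns an isomorphism of $L^p$-spaces into an embedding of non-hyperfinite factors. Our purpose is to obtain such a result.

Call an action of a countable group $\Gamma$ on a tracial von Neumann algebra $\Q$ \emph{admissible} if $\Q$ is diffuse and hyperfinite with separable predual, and the action is trace preserving, properly outer, and ergodic on the center of $\Q$. Then $\Q\rtimes\Gamma$ is a ${\rm II}_1$ factor. Free ergodic actions on a nonatomic standard probability space and outer actions on $\R$ are admissible.

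\medskip
\noindent{\bf Theorem.}
Let $1\leq p\neq2<\infty$, let $\M=\Q\rtimes\F_n$ for an admissible action of a free group, $2\leq n\leq\infty$, and let $\N$ be any ${\rm II}_1$ factor. The following are equivalent:
\begin{itemize}
\item[(i)] For some $k$, $L^p(\M)$ is isomorphic to a complemented subspace of $L^p(\N\otimes M_k)$;
\item[(ii)] For some $k$, there is a non zero separating map $L^p(\M)\to L^p(\N\otimes M_k)$;
\item[(iii)] $\M$ embeds into an amplification of $\N$ or of $\N^{op}$.
\end{itemize}
If $p>2$, the word ``complemented'' can be omitted. The equivalence also holds with a complete isomorphism in (i), a direct Yeadon type factorization in (ii), and $\N$ alone in (iii).

\medskip
This follows from a structure result, Theorem \ref{structure}, which holds for every separable ${\rm II}_1$ factor with a regular diffuse hyperfinite subalgebra, in particular for every one with a Cartan subalgebra. For each $1\leq p\neq 2<\infty$ we obtain the following consequences.
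\begin{itemize}
\item[(a)] Two McDuff factors of the form $\Q\rtimes\F_n$ have isomorphic $L^p$-spaces if and only if each embeds into the other or into its opposite. They have completely isomorphic $L^p$-spaces if and only if each embeds into the other.
\item[(b)] For an admissible action, $L^p(\Q\rtimes\Gamma)$ is isomorphic to $L^p(\R)$ if and only if $\Gamma$ is amenable. If $\Gamma$ is not amenable, it is not isomorphic to the $L^p$-space of a free group factor either.
\item[(c)] The spaces $L^p(\R\rtimes\F_2)$ fall into continuum many isomorphism classes.
\end{itemize}

The proof starts from an idea of Johnson, Maurey, Schechtman and Tzafriri \cite{JMST}, who attach a positive operator to a map $T$ on $L^p(0,1)$ by averaging $|Tx|^2$ over signs; see also \cite{ES,K} for $p\leq 1$. We average $T(ux)^*T(uy)$ over unitaries $u$. No invariant mean on the normalizer of $\Q$ is available, so we only ask the average to be stationary, in the sense of Furstenberg \cite{F}. Martingale convergence then makes up for the missing invariance and yields a finite dimensional bimodule, in the spirit of Popa's intertwining technique \cite{Po}. Section 2 collects the tools. The structure result is proved in Section 3, and the above statements in Section 4, which ends with the questions that remain open.

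%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
We fix notation and prove two preparatory lemmas. We refer to \cite{PX} for noncommutative $L^p$-spaces and to \cite{Ta,AP} for von Neumann algebras and their modules.

Finite von Neumann algebras come with a normal faithful finite trace $\tau$, normalized in the case of a factor. We write $\langle x,y\rangle=\tau(x^*y)$, and adjoints of operators are taken with respect to this pairing. For a countable matrix over $L^p(\N)$, $\norm{[a_{ij}]}_p$ denotes the norm in $L^p(B(\ell^2)\overline\otimes\N)$. A map is completely bounded if it is bounded for these norms when applied entrywise. The Banach spaces $L^p(\N^{op})$ and $L^p(\N)$ coincide, and the norm of $[a_{ij}]$ over $\N^{op}$ is the norm of $[a_{ji}]$ over $\N$; see \cite[Section 4]{LMZ3}.

An amplification of a ${\rm II}_1$ factor $\N$ is an algebra $e(\N\otimes M_k)e$, with $e$ a non zero projection. An embedding of von Neumann algebras is an injective unital normal $*$-homomorphism. A subalgebra $\Q\subset\M$ is regular if $\M$ is generated by the normalizer $\{u\in U(\M):u\Q u^*=\Q\}$.

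Let $\PP$ be a finite von Neumann algebra and $H$ a normal right $\PP$-module. We may write $H=e(\ell^2_I\otimes L^2(\PP))$ for a projection $e\in B(\ell^2_I)\overline\otimes\PP$, and view the vectors of $H$ as columns. The algebra of bounded module maps is $\End_\PP(H)=e(B(\ell^2_I)\overline\otimes\PP)e$, with its canonical semifinite trace $\Tr$. For $\xi,\xi'\in H$, the element $\xi^*\xi'\in L^1(\PP)$ is determined by $\tau(\xi^*\xi' b)=\langle\xi,\xi' b\rangle$, $b\in\PP$. The element $\xi\xi^*\in L^1(\End_\PP(H))$ has the same distribution on $(0,\infty)$ as $\xi^*\xi$. If $\PP$ is a ${\rm II}_1$ factor, every non zero corner of finite trace of $\End_\PP(H)$ is an amplification of $\PP$.

Let $\Z$ be an abelian von Neumann algebra. Each $m\in\Z_*^+$ has a square root $\sqrt m$ in the positive cone of the standard Hilbert space $L^2(\Z)$, and automorphisms of $\Z$ act unitarily on $L^2(\Z)$, compatibly with square roots. Passing to densities, we see that for $m,m_1,m_2\in\Z_*^+$,
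\begin{equation}\label{hell}
m\leq m_1\ \hbox{ and }\ m\leq\lambda m_2\quad\Longrightarrow\quad m(1)\leq\lambda^{\frac12}\langle\sqrt{m_1},\sqrt{m_2}\rangle.
\end{equation}

Let $\mu$ be a symmetric probability measure with full support on a countable group $G$, and let $\mu_n$ be its $n$-th convolution power. If $\varpi$ is a unitary representation of $G$, then $\varpi(\mu)=\sum_g\mu(g)\varpi(g)$ is selfadjoint with spectrum in $(-1,1]$, and its fixed vectors are the $G$-invariant ones. Hence
\begin{equation}\label{met}
\varpi(\mu_n)\longrightarrow\hbox{the projection onto the invariant vectors, strongly.}
\end{equation}

Let $2\leq s<\infty$ and let $a=(a_i)$ be a countable family in a noncommutative $L^s$-space with $\sum_i\norm{a_i}_s^2<\infty$. Put
$$
\rc(a)=\max\Bigl\{\Bignorm{\sum_i a_i^*a_i}_{s/2}^{1/2},\ \Bignorm{\sum_i a_ia_i^*}_{s/2}^{1/2}\Bigr\}.
$$
The noncommutative Khintchine inequality \cite{LP,PX} provides $\kappa=\kappa(s)$ such that, for independent random signs $\epsilon_i$,
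\begin{equation}\label{khin}
\rc(a)\leq\Bigl(\E\Bignorm{\sum_i\epsilon_ia_i}_s^s\Bigr)^{1/s}\leq\kappa\rc(a).
\end{equation}
For a doubly indexed family, and a second independent family of signs $\epsilon'_j$, let
$$
\Rad(a)=\Bigl(\E\Bignorm{\sum_{i,j}\epsilon_i\epsilon_j'a_{ij}}_s^s\Bigr)^{1/s}.
$$

\begin{lemma}\label{twoterms}
Let $A\colon L^s(\M)\to L^s(\N)$ be a contraction, $2\leq s<\infty$, and let $y=(y_{ij})$ satisfy $\sum_{i,j}\norm{y_{ij}}_s^2<\infty$. Then $\norm{[y_{ij}]}_s\leq\Rad(y)$ and
$$
\Rad(Ay)\leq\kappa^2\bigl(\norm{[Ay_{ij}]}_s+\norm{[Ay_{ji}]}_s\bigr)+2\kappa^3\rc(y).
$$
\end{lemma}

\begin{proof}
Apply \eqref{khin} in the variable $i$, then in the variable $j$. For any family $a$, this compares $\Rad(a)$ with the norms of the four elements
$$
\sum e_{i1}\otimes e_{j1}\otimes a_{ij},\quad \sum e_{1i}\otimes e_{1j}\otimes a_{ij},\quad \sum e_{i1}\otimes e_{1j}\otimes a_{ij},\quad \sum e_{1i}\otimes e_{j1}\otimes a_{ij}.
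$$
Namely $\Rad(a)$ is at least their maximum and at most $\kappa^2$ times their sum. The first two norms are at most $\rc(a)$, and the last two are $\norm{[a_{ij}]}_s$ and $\norm{[a_{ji}]}_s$. Finally \eqref{khin}, applied with independent signs $\epsilon_{ij}$, gives $\rc(Ay)\leq\kappa\rc(y)$.
\end{proof}

The next lemma will reduce the case $p<2$ to an exponent $s>2$. For $p=1$ we need the following form of the noncommutative Grothendieck inequality \cite{H}. If $D$ is a weak$^*$-to-weak continuous linear map from a von Neumann algebra into a Hilbert space, there is a normal state $\phi$ such that
\begin{equation}\label{groth}
\norm{Dy}^2\leq2\norm{D}^2\phi(y^*y+yy^*)\qquad\hbox{for all } y.
\end{equation}

\begin{lemma}\label{pair}
Let $\M,\N$ be ${\rm II}_1$ factors and $1\leq p<2$. Let $T\colon L^p(\M)\to L^p(\N)$ and $S\colon L^p(\N)\to L^p(\M)$ be bounded, with $ST=I$. There exist $2<s<\infty$, bounded maps $T_1\colon L^s(\M)\to L^s(\N)$ and $T_2\colon L^{s'}(\M)\to L^{s'}(\N)$, and $\psi\in\M_*^+$ with $\psi(1)\leq\frac18$, such that
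$$
{\rm Re}\,\langle T_1y,T_2y\rangle\geq\tfrac34\norm{y}_2^2-\psi(y^*y+yy^*)\qquad(y\in\M).
$$
If $T$ is completely bounded, so is $T_2$.
\end{lemma}

\begin{proof}
If $p>1$, take $s=p'$, $T_1=S^*$, $T_2=T$ and $\psi=0$. Assume that $p=1$ and take $s=4$.

Apply \eqref{groth} to $S^*\colon\M\to\N\subset L^2(\N)$. Choose a spectral projection $e'$ of the density of the resulting state, on which this density is bounded, with $\tau(1-e')\leq\frac1{16}$. The map $T_1(y)=S^*(e'ye')$ is bounded from $\M$ into $\N$ and, by \eqref{groth}, from $L^2(\M)$ into $L^2(\N)$. By interpolation it is bounded on $L^4$. Moreover
$$
\langle T_1y,Ty\rangle=\norm{e'ye'}_2^2\geq\norm{y}_2^2-\tau\bigl((1-e')(y^*y+yy^*)\bigr).
$$

Next apply \eqref{groth} to $T^*\colon\N\to\M\subset L^2(\M)$. Let $h$ be the density of the resulting state, let $e=\chi_{[0,\lambda]}(h)$ and let $T_2=eT(\cdot)e$. As above, $z\mapsto T^*(eze)$ is bounded on $L^2$. Hence $T_2$ is bounded on $L^1$ and on $L^2$, and so on $L^{4/3}$. Since bounded maps on $L^2$ are completely bounded, $T_2$ is completely bounded on $L^{4/3}$ if $T$ is completely bounded on $L^1$.

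If $\norm z_\infty\leq1$, the element $w=z-eze$ satisfies $\norm w_\infty\leq2$ and $\norm{w}_2^2\leq2\tau(1-e)$. So $\tau(h(w^*w+ww^*))\to0$ as $\lambda\to\infty$, uniformly in $z$. For $\lambda$ large, the map
$$
D\colon\M\longrightarrow L^2(\M),\qquad Dy=T^*\bigl(T_1y-e(T_1y)e\bigr),
$$
therefore has norm at most $\frac18$. Let $\phi$ be given by \eqref{groth} for $D$. Then
$$
|\langle T_1y,Ty-T_2y\rangle|=|\langle Dy,y\rangle|\leq\tfrac14\norm y_2^2+\norm{Dy}_2^2\leq\tfrac14\norm y_2^2+\tfrac1{32}\phi(y^*y+yy^*).
$$
The result follows with $\psi=\tau((1-e')\,\cdot\,)+\frac1{32}\phi$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{isomorphic embeddings and normalizers}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
In this section we pass from an embedding of Banach spaces to an embedding of von Neumann algebras. We successively construct a lower estimate on certain matrices, a stationary kernel, and an invariant bimodule.

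The following data are fixed throughout the section. We let $\M$ be a ${\rm II}_1$ factor with separable predual and $\Q\subset\M$ a regular diffuse hyperfinite subalgebra. We let $G$ be a countable subgroup of the normalizer of $\Q$ which generates $\M$, and $\mu$ a symmetric probability measure on $G$ with full support. We choose an increasing sequence of finite dimensional unital subalgebras $\Q_l$ generating $\Q$, and for each $l$ a finite group $W_l\subset U(\Q_l)$ which spans $\Q_l$. Finally $\N$ is a ${\rm II}_1$ factor, $1\leq p\neq2<\infty$, and
$$
T\colon L^p(\M)\longrightarrow L^p(\N)
$$
is an isomorphism onto its range, this range being complemented if $p<2$. We speak of the \emph{complete case} if $T$ is a complete isomorphism onto its range. We set $\PP=\N$ in the complete case and $\PP=\N\oplus\N^{op}$, with the trace $\tau\oplus\tau$, otherwise.

By a measure we mean a countably supported probability measure on $U(\M)$. For a projection $f\in\M$ and a measure $\nu$, put
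$$
f_\nu=\sum_r\nu(r)\,rfr^*\qquad\hbox{and}\qquad f^\nu=\sum_r\nu(r)\,r^*fr.
$$
Given $\epsilon>0$, we say that $\nu$ is \emph{left $(f,\epsilon)$-mixing} if $\norm{f_\nu-\tau(f)1}_2\leq\epsilon$, and \emph{right $(f,\epsilon)$-mixing} if $\norm{f^\nu-\tau(f)1}_2\leq\epsilon$. Since $G$ generates a factor, \eqref{met} applied to the conjugation action on $L^2(\M)$ shows that $\mu_n$ has both properties for all large $n$.

\begin{proposition}\label{lower}
There exist $1<q<\infty$, a contraction $V\colon L^{2q}(\M)\to L^{2q}(\PP)$, a projection $f\in\Q$ and $\delta,\epsilon>0$ such that
$$
\Bignorm{\bigl[\sqrt{\nu(r)\rho(x)}\;V(rfx)\bigr]_{r,x}}_{2q}\geq\delta
$$
whenever $\nu$ is left $(f,\epsilon)$-mixing and $\rho$ is right $(f,\epsilon)$-mixing.
\end{proposition}

\begin{proof}
If $p>2$, let $s=p$, $A=T$ and $\psi=0$. If $p<2$, take $s,T_1,T_2,\psi$ from Lemma \ref{pair} and let $A=T_1$. After rescaling, we may assume that $\norm A\leq1$. We set $q=s/2$.

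Let $f\in\Q$ be a projection of trace $t>0$, to be chosen later, and put $y_{r,x}=\sqrt{\nu(r)\rho(x)}\,rfx$. The matrix $[y_{r,x}]$ is the product of an isometric column, of $f$, and of a coisometric row. Hence
\begin{equation}\label{rankone}
\norm{[y_{r,x}]}_u=t^{1/u}\qquad(1\leq u<\infty).
\end{equation}
Also $\sum y_{r,x}y_{r,x}^*=f_\nu$ and $\sum y_{r,x}^*y_{r,x}=f^\rho$. On the unit ball of $\M$, the $L^q$-norm and $\psi$ are continuous for the $L^2$-norm. So we may choose $\epsilon>0$, depending on $f$, such that for all left mixing $\nu$ and right mixing $\rho$,
\begin{equation}\label{flat}
\rc(y)\leq\sqrt{2t}\qquad\hbox{and}\qquad\psi(f_\nu+f^\rho)\leq t/2.
\end{equation}

We claim that there is $c>0$, independent of $f$, such that
\begin{equation}\label{claim}
\Rad(Ay)\geq ct^{1/s},\qquad\hbox{and in the complete case}\quad\norm{[Ay_{r,x}]}_s\geq ct^{1/s}.
\end{equation}
If $p>2$, this follows from \eqref{rankone} and the first assertion of Lemma \ref{twoterms}, since $T$ is bounded below. If $p<2$, Lemma \ref{pair} and \eqref{flat} give
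\begin{equation}\label{pairing}
{\rm Re}\sum_{r,x}\langle T_1y_{r,x},T_2y_{r,x}\rangle\geq t/4.
\end{equation}
The sum equals $\E\langle T_1Y,T_2Y\rangle$, where
$$
Y=\Bigl(\sum_r\epsilon_r\sqrt{\nu(r)}\,r\Bigr)f\Bigl(\sum_x\epsilon'_x\sqrt{\rho(x)}\,x\Bigr).
$$
The support of $Y$ has trace at most $t$, so $\norm Y_{s'}\leq t^{1/s'-1/2}\norm Y_2$. As $\E\norm Y_2^2=t$, we get $(\E\norm Y_{s'}^{s'})^{1/s'}\leq t^{1/s'}$. H\"older's inequality now yields $t/4\leq\Rad(Ay)\norm{T_2}\,t^{1/s'}$. In the complete case, \eqref{pairing} and \eqref{rankone} also yield $t/4\leq\norm{[Ay_{r,x}]}_s\norm{T_2}_{cb}\,t^{1/s'}$. This proves \eqref{claim}.

In the complete case we take $V=A$ and any $f\neq0$. Otherwise, as $\Q$ is diffuse and $s>2$, we may choose $f$ so that $2\kappa^3\sqrt{2t}\leq\frac c2t^{1/s}$. By Lemma \ref{twoterms}, \eqref{flat} and \eqref{claim}, either the matrix $[Ay_{r,x}]$ or its transpose has norm at least $ct^{1/s}/(4\kappa^2)$. So the map $V(x)=\frac12(Ax,Ax)\in L^s(\N)\oplus L^s(\N^{op})$ has the required property.
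\end{proof}

We fix $q,V,f,\delta,\epsilon$ as in Proposition \ref{lower}, and write ``mixing'' for ``$(f,\epsilon)$-mixing''. A \emph{kernel} is a sesquilinear map $K\colon\M\times\M\to L^q(\PP)$, linear in the second variable, such that all finite matrices $[K(x_i,x_j)]$ are positive and
$$
\norm{K(x,y)}_q\leq\norm x_{2q}\norm y_{2q}.
$$
Since $L^q(\PP)$ is reflexive, the kernels form a compact convex set for the topology of pointwise weak convergence.

\begin{proposition}\label{kernel}
There is a kernel $K$ with the following properties.
\begin{itemize}
\item[(i)] $K(ax,y)=K(x,a^*y)$ for all $a\in\Q$ and $x,y\in\M$.
\item[(ii)] $K(x,y)=\sum_{g}\mu(g)K(gx,gy)$ for all $x,y\in\M$.
\item[(iii)] For every right mixing measure $\rho$,
$$
\Bignorm{\bigl[\sqrt{\rho(x)\rho(x')}\;K(fx,fx')\bigr]_{x,x'}}_q\geq\delta^2.
$$
\end{itemize}
\end{proposition}

\begin{proof}
Every measure $\nu$ defines a kernel $K_\nu(x,y)=\sum_r\nu(r)V(rx)^*V(ry)$. Let $\mathcal C$ be the set of all $K_\nu$ with $\nu$ left mixing. It is convex. We first show that (iii) holds for every $K$ in its closure.

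Fix $\rho$ and denote the matrix in (iii) by $\Phi(K)$. The map $\Phi$ is affine. It is continuous into $L^q(B(\ell^2)\overline\otimes\PP)$ with its weak topology, because $\norm{\Phi(K)}_q\leq1$ and each entry is weakly continuous. We have $\Phi(K_\nu)=X^*X$, where $X$ is the matrix in Proposition \ref{lower}. Hence all elements of $\Phi(\mathcal C)$ have norm at least $\delta^2$. As this set is convex, its weak closure is its norm closure, and (iii) follows on $\overline{\mathcal C}$.

Let $\omega_l$ be the uniform measure on $W_l$. The kernel $K_{\omega_l}$ satisfies (i) for $a\in W_l$, hence for $a\in\Q_l$. Let $K^0$ be a cluster point of the sequence $(K_{\omega_l})$. It satisfies (i) for $a\in\bigcup_l\Q_l$, hence for all $a\in\Q$ by Kaplansky's density theorem and $L^{2q}$-continuity. Define
$$
K^n(x,y)=\sum_g\mu_n(g)K^0(gx,gy)\qquad(n\geq1).
$$
Since $G$ normalizes $\Q$, each $K^n$ satisfies (i). Moreover $K^n$ is a cluster point of the kernels $K_{\omega_l*\mu_n}$ as $l\to\infty$. The element $f_{\omega_l*\mu_n}$ is an average of unitary conjugates of $f_{\mu_n}$, so $\omega_l*\mu_n$ is left mixing whenever $\mu_n$ is. Thus $K^n\in\overline{\mathcal C}$ for all large $n$.

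Let $K$ be a cluster point of the Ces\`aro means of $(K^n)$. It lies in $\overline{\mathcal C}$ and satisfies (i). It satisfies (ii) because $K^{n+1}(x,y)=\sum_g\mu(g)K^n(gx,gy)$.
\end{proof}

Let $H$ be the Hilbert space obtained from the algebraic tensor product $\M\otimes\PP$ and the form
$$
\langle x\otimes b,\,y\otimes b'\rangle=\tau\bigl(b^*K(x,y)b'\bigr).
$$
It is a normal right $\PP$-module, and the vectors $\zeta(x)=x\otimes1$ satisfy $\zeta(x)^*\zeta(y)=K(x,y)$. By property (i), the formula $\pi(a)(x\otimes b)=ax\otimes b$ defines a unital $*$-representation $\pi\colon\Q\to\End_\PP(H)$. It is normal by the $L^{2q}$-continuity of $K$. By property (ii), the formula $R_g(x\otimes b)=gx\otimes b$ defines a bounded operator $R_g\in\End_\PP(H)$ for each $g\in G$, and
\begin{equation}\label{Rg}
R_g\pi(a)=\pi(gag^*)R_g,\qquad R_g\zeta(1)=\zeta(g),\qquad\sum_g\mu_n(g)R_g^*R_g=1\quad(n\geq1).
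\end{equation}

The operators $R_g$ need not be unitary, so we pass to a larger module on which $G$ acts unitarily. On $\HH=\ell^2(G)\otimes H$, define
$$
\Pi(a)(\delta_g\otimes\xi)=\delta_g\otimes\pi(g^*ag)\xi\qquad\hbox{and}\qquad U_h(\delta_g\otimes\xi)=\delta_{hg}\otimes\xi.
$$
These operators belong to $\A=\End_\PP(\HH)$, and $U_h\Pi(a)U_h^*=\Pi(hah^*)$. Let $\B=\Pi(\Q)'\cap\A$ and let $\Z$ be the center of $\B$. The maps $\alpha_h={\rm Ad}\,U_h$ define an action of $G$ on $\B$ which preserves $\Tr$. We identify $H$ with $\delta_1\otimes H$, so that $\pi(\Q)'\cap\End_\PP(H)$ is a corner of $\B$. To each $y\in\B_+$ of finite trace we associate the functional
$$
m_y\in\Z_*^+,\qquad m_y(c)=\Tr(cy).
$$
Equivalent projections of $\B$ give the same functional, and $m_{\alpha_h(y)}=m_y\circ\alpha_h^{-1}$.

\begin{proposition}\label{invariant}
There exist a projection $F\in\B$ of finite trace and an $\alpha$-invariant functional $m\in\Z_*^+$ such that $\langle\sqrt m,\sqrt{m_F}\rangle>0$.
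\end{proposition}

\begin{proof}
\emph{Step 1: averaging over $\Q$.} For $g\in G$ and $l\geq1$, let
$$
\mathcal E_l^g(y)=\frac1{|W_l|}\sum_{b\in W_l}\pi(gbg^*)\,y\,\pi(gbg^*)^*.
$$
On $L^2(\End_\PP(H))$, these are orthogonal projections. As $l\to\infty$ they decrease to the projection $\mathcal E$ onto the elements which commute with $\pi(\Q)$, and this limit does not depend on $g$. They are also contractions on $L^1$ and $L^\infty$. Hence $\mathcal E$ extends to a positive contraction on $L^q$, and $\mathcal E_l^g\to\mathcal E$ strongly on $L^q$. For $y\geq0$ we have $\Tr\mathcal E(y)\leq\Tr y$ and $\norm{\mathcal E(y)}_\infty\leq\norm y_\infty$.

Let $z=\mathcal E(\zeta(1)\zeta(1)^*)$ and $C=\tau(K(1,1))$, so that $\Tr z\leq C$. By \eqref{Rg} we have $\mathcal E_l^g(\zeta(g)\zeta(g)^*)=R_g\mathcal E_l^1(\zeta(1)\zeta(1)^*)R_g^*$. Thus
\begin{equation}\label{zg}
R_gzR_g^*=\mathcal E\bigl(\zeta(g)\zeta(g)^*\bigr)\qquad\hbox{and}\qquad\norm{R_gzR_g^*}_q\leq\norm{K(g,g)}_q\leq1.
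\end{equation}
Put $\eta_n=\sum_g\mu_n(g)R_gzR_g^*$. By \eqref{Rg}, $\Tr\eta_n=\Tr z\leq C$.

From now on $n$ is so large that $\mu_n$ is right mixing. Then $\rho=\mu_n*\omega_l$ is right mixing too, since $f^\rho$ is an average of unitary conjugates of $f^{\mu_n}$. The matrix in Proposition \ref{kernel} (iii) is $X^*X$, where $X$ is the row with entries $\sqrt{\rho(x)}\,\zeta(fx)$. Since $\zeta(fx)=\pi(f)\zeta(x)$ and $\zeta(gb)=\pi(gbg^*)\zeta(g)$ for $b\in W_l$,
$$
\delta^2\leq\norm{XX^*}_q\leq\Bignorm{\sum_x\rho(x)\zeta(x)\zeta(x)^*}_q=\Bignorm{\sum_g\mu_n(g)\,\mathcal E_l^g\bigl(\zeta(g)\zeta(g)^*\bigr)}_q.
$$
Letting $l\to\infty$, we obtain $\norm{\eta_n}_q\geq\delta^2$.

\smallskip
\emph{Step 2: a truncation which is uniform in $n$.} Let $g_1,g_2,\ldots$ be independent random elements of $G$ with law $\mu$, on a probability space $\Omega$. By Proposition \ref{kernel} (ii),
$$
X_n=K(g_n\cdots g_1,\,g_n\cdots g_1)
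$$
is a martingale with values in the unit ball of $L^q(\PP)$. This space is reflexive, so $(X_n)$ converges in $L^q(\Omega;L^q(\PP))=L^q(L^\infty(\Omega)\overline\otimes\PP)$. For $X\geq0$ in the latter space, $\norm{(X-\lambda)_+}_q$ is the distance from $X$ to the set of elements of operator norm at most $\lambda$. It is thus a $1$-Lipschitz function of $X$, and it decreases to $0$ as $\lambda\to\infty$. By compactness there is $\lambda>0$ such that
$$
\Bigl(\sum_g\mu_n(g)\bignorm{(K(g,g)-\lambda)_+}_q^q\Bigr)^{1/q}\leq\delta^2/2\qquad\hbox{for all } n.
$$
Define
$$
\eta_n'=\sum_g\mu_n(g)\,\mathcal E\bigl(\min(\zeta(g)\zeta(g)^*,\lambda)\bigr)\ \in\B,
$$
the minimum being taken by functional calculus. Then $0\leq\eta'_n\leq\eta_n$, $\norm{\eta_n'}_\infty\leq\lambda$ and $\Tr\eta'_n\leq C$. Since $\zeta(g)\zeta(g)^*$ and $K(g,g)$ have the same distribution, $\norm{\eta_n-\eta_n'}_q\leq\delta^2/2$, and so $\norm{\eta_n'}_q\geq\delta^2/2$. Interpolating with the $L^1$ bound if $q<2$, and with the $L^\infty$ bound if $q>2$, we find $c_1>0$ independent of $n$ such that
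\begin{equation}\label{c1}
\sum_g\mu_n(g)\Tr(\eta_n'R_gzR_g^*)=\Tr(\eta_n'\eta_n)\geq\norm{\eta_n'}_2^2\geq3c_1.
\end{equation}

\smallskip
\emph{Step 3: reduction to a fixed projection.} Choose $\beta>0$ so small that the projection $F=\chi_{(\beta,\infty)}(z)$ satisfies $\lambda\Tr(z(1-F))\leq c_1$. It belongs to $\B$ and has finite trace. By \eqref{Rg},
$$
\sum_g\mu_n(g)\Tr\bigl(\eta_n'R_gz(1-F)R_g^*\bigr)\leq\lambda\Tr(z(1-F))\leq c_1.
$$
Let $y_g=R_gzFR_g^*$. It commutes with $\pi(\Q)$, so its support $E_g$ belongs to $\B$, and $\norm{y_g}_q\leq1$ by \eqref{zg}. Choose $\lambda'>0$ with $\lambda\lambda'^{\,1-q}\leq c_1$. As $y_g\leq\lambda'E_g+\lambda'^{\,1-q}y_g^q$, we have
$$
\Tr(\eta_n'y_g)\leq\lambda'\Tr(\eta_n'E_g)+c_1.
$$
Combining these two estimates with \eqref{c1}, we obtain
\begin{equation}\label{overlap}
\sum_g\mu_n(g)\Tr(\eta_n'E_g)\geq c_1/\lambda'.
\end{equation}

Let $\widetilde R_g\in\A$ be the operator which maps $\delta_g\otimes\xi$ to $\delta_1\otimes R_g\xi$ and vanishes on the other summands of $\HH$. By \eqref{Rg} it commutes with $\Pi(\Q)$. The projection $E_g$ is the left support of $\widetilde R_g\alpha_g(F)$. Hence $E_g\precsim\alpha_g(F)$ in $\B$.

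\smallskip
\emph{Step 4: conclusion.} The functional $c\mapsto\Tr(c\eta_n'E_g)$ on $\Z$ is positive. It is dominated by $m_{\eta_n'}$, and also by $\lambda m_{E_g}\leq\lambda m_{\alpha_g(F)}$. Let $\varpi$ be the unitary representation of $G$ on $L^2(\Z)$ induced by $\alpha$. By \eqref{hell} and \eqref{overlap},
$$
c_1/\lambda'\leq\lambda^{\frac12}\bigl\langle\sqrt{m_{\eta_n'}},\,\varpi(\mu_n)\sqrt{m_F}\bigr\rangle\leq(\lambda C)^{\frac12}\bignorm{\varpi(\mu_n)\sqrt{m_F}}.
$$
This holds for all large $n$. By \eqref{met}, the orthogonal projection $\xi$ of $\sqrt{m_F}$ onto the invariant vectors is non zero. It is a limit of positive vectors, so $\xi=\sqrt m$ for an invariant $m\in\Z_*^+$. Finally $\langle\sqrt m,\sqrt{m_F}\rangle=\norm\xi^2>0$.
\end{proof}

\begin{lemma}\label{projection}
There is a non zero projection $P\in\B$ of finite trace such that $\alpha_g(P)$ is equivalent to $P$ in $\B$ for every $g\in G$.
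\end{lemma}

\begin{proof}
Let $F$ and $m$ be given by Proposition \ref{invariant}. Since $m$ and $m_F$ are not mutually singular, there are $L>0$ and a projection $c_0\in\Z$ such that $c_0F\neq0$ and $m_{c_0F}\leq Lm$. Let $\mathcal S$ be the set of projections $P\in\B$ of finite trace with $m_P\leq Lm$. It is $\alpha$-invariant and stable under increasing suprema. By Zorn's lemma it has a maximal element $P\geq c_0F$.

Let $P'\in\mathcal S$. The comparison theorem provides a projection $c\in\Z$ with $cP\precsim cP'$ and $(1-c)P'\precsim(1-c)P$. These projections are finite, so there is a unitary $v\in\B$ with $cP\leq c\,vP'v^*$. The projection $(1-c)P+c\,vP'v^*$ belongs to $\mathcal S$ and dominates $P$, hence it equals $P$. Thus $cP\sim cP'$, and $P'\precsim P$. Now take $P'=\alpha_g(P)$. It has the same finite trace as $P$, so $P'\sim P$.
\end{proof}

\begin{theorem}\label{structure}
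Let $\M$ be a ${\rm II}_1$ factor with separable predual, let $\Q\subset\M$ be a regular diffuse hyperfinite subalgebra and let $G$ be a countable subgroup of its normalizer. Let $\N$ be a ${\rm II}_1$ factor and $1\leq p\neq2<\infty$. Assume that $L^p(\M)$ is isomorphic to a subspace of $L^p(\N)$, complemented if $p<2$.

Then there exist an amplification $\widetilde\N$ of $\N$ or of $\N^{op}$, an embedding $\theta\colon\Q\to\widetilde\N$ and unitaries $w_g\in\widetilde\N$ such that
$$
w_g\theta(a)w_g^*=\theta(gag^*)\qquad(g\in G,\ a\in\Q).
$$
If the isomorphism is complete, $\widetilde\N$ can be taken to be an amplification of $\N$.
\end{theorem}

\begin{proof}
Enlarging $G$, we may assume that it generates $\M$, so the above constructions apply. Let $P$ be given by Lemma \ref{projection}. The right action of a central projection of $\PP$ defines a central, $\alpha$-invariant projection of $\A$. Cutting $P$ by one of these, we may assume that $P\HH$ is a module over just one of the factors $\N$ and $\N^{op}$. Then $\widetilde\N=P\A P$ is an amplification of that factor.

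Choose $v_g\in\B$ with $v_g^*v_g=\alpha_g(P)$ and $v_gv_g^*=P$, and set
$$
\theta(a)=\Pi(a)P\qquad\hbox{and}\qquad w_g=v_gU_gP.
$$
Then $\theta$ is a unital normal $*$-homomorphism, $w_g$ is a unitary of $\widetilde\N$, and
$$
w_g\theta(a)w_g^*=v_g\Pi(gag^*)\alpha_g(P)v_g^*=\theta(gag^*).
$$
The kernel of $\theta$ is $\Q e$ for a projection $e\neq1$ which commutes with $G$. Since $G$ generates a factor, $e=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{a characterization of embeddings and isomorphisms for crossed products}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
We now apply Theorem \ref{structure} to $\M=\Q\rtimes_\sigma\Gamma$, where $\sigma$ is an admissible action, and to the group $G$ of canonical unitaries $u_g$, $g\in\Gamma$. We obtain an embedding $\theta\colon\Q\to\widetilde\N$ and unitaries $w_g$ with $w_g\theta(a)w_g^*=\theta(\sigma_g(a))$.

We need two observations. First, $\tau\circ\theta$ is a $\sigma$-invariant normal tracial state on $\Q$. It equals $\tau$, because $\sigma$ is ergodic on the center. Second, for $x\in\widetilde\N$ and $g\neq1$,
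\begin{equation}\label{outer}
x\theta(a)=\theta(\sigma_g(a))x\ \hbox{ for all }a\in\Q\quad\Longrightarrow\quad\tau(x\theta(a))=0\ \hbox{ for all }a\in\Q.
\end{equation}
Indeed the conditional expectation of $x$ onto $\theta(\Q)$ satisfies the same relation as $x$, so it vanishes by proper outerness.

\begin{theorem}\label{main}
Let $1\leq p\neq2<\infty$, let $\M=\Q\rtimes\F_n$ for an admissible action, $2\leq n\leq\infty$, and let $\N$ be a ${\rm II}_1$ factor. The following are equivalent.
\begin{itemize}
\item[(i)] For some $k$, $L^p(\M)$ is isomorphic to a complemented subspace of $L^p(\N\otimes M_k)$.
\item[(ii)] For some $k$, there is a non zero separating map $L^p(\M)\to L^p(\N\otimes M_k)$.
\item[(iii)] $\M$ embeds into an amplification of $\N$ or of $\N^{op}$.
\end{itemize}
If $p>2$, the word ``complemented'' can be omitted from (i). The equivalence remains true with ``completely isomorphic'' in (i), a direct Yeadon type factorization in (ii), and $\N$ alone in (iii).
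\end{theorem}

\begin{proof}
$(i)\implies(iii)$ Apply Theorem \ref{structure} to the factor $\N\otimes M_k$, which has the same amplifications as $\N$. Keep the unitaries $w_g$ for the free generators $g$ of $\F_n$, and redefine the others so that $g\mapsto w_g$ is a group homomorphism. We still have $w_g\theta(a)w_g^*=\theta(\sigma_g(a))$ for all $g$. So $au_g\mapsto\theta(a)w_g$ defines a $*$-homomorphism on the algebraic crossed product. By the two observations above it preserves the trace. Therefore it extends to an embedding of $\M$ into $\widetilde\N$.

$(iii)\implies(i),(ii)$ Let $J\colon\M\to e(\N\otimes M_k)e$ be an embedding. Since $\M$ is a factor, $J$ multiplies the trace by a constant. So a multiple of $J$ extends to a complete isometry $L^p(\M)\to L^p(\N\otimes M_k)$, with a direct Yeadon type factorization. Compression by $e$, followed by the conditional expectation onto $J(\M)$, is a completely contractive projection onto its range. For an embedding into an amplification of $\N^{op}$, apply this to $\N^{op}$ and use the isometric identification of $L^p((\N\otimes M_k)^{op})$ with $L^p(\N\otimes M_k)$, which is separating.

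$(ii)\implies(iii)$ By \cite{LMZ,HRW}, the map has a Yeadon type factorization. Its Jordan homomorphism is non zero, and is the sum of a normal $*$-homomorphism and a normal anti-$*$-homomorphism. One of them is non zero, hence injective.

The same arguments prove the last two assertions.
\end{proof}

Recall that a ${\rm II}_1$ factor $\M$ is McDuff if $\M\simeq\M\overline\otimes\R$. It is then isomorphic to all its amplifications. If $\Q\rtimes\F_n$ comes from an admissible action, so does the McDuff factor $(\Q\rtimes\F_n)\overline\otimes\R=(\Q\overline\otimes\R)\rtimes\F_n$.

\begin{theorem}\label{classification}
Let $1\leq p\neq2<\infty$ and let $\M_1,\M_2$ be McDuff factors which are crossed products by admissible actions of free groups.
\begin{itemize}
\item[(i)] $L^p(\M_1)$ and $L^p(\M_2)$ are isomorphic if and only if $\M_1$ embeds into $\M_2$ or $\M_2^{op}$, and $\M_2$ embeds into $\M_1$ or $\M_1^{op}$.
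\item[(ii)] They are completely isomorphic if and only if $\M_1$ embeds into $\M_2$ and $\M_2$ embeds into $\M_1$.
\end{itemize}
\end{theorem}

\begin{proof}
The conditions are necessary by Theorem \ref{main}. For the converse we use Pe{\l}czy\'nski's decomposition method. Let $X_i=L^p(\M_i)$ and let $(e_j)_{j\geq1}$ be non zero orthogonal projections in $\M_i$. Since $e_j\M_ie_j\simeq\M_i$, the map $x\mapsto\sum_je_jxe_j$ projects $X_i$ onto a copy of $\ell^p(X_i)$. So $X_i\simeq\ell^p(X_i)\oplus Y_i$ for some $Y_i$, and therefore $X_i\simeq X_i\oplus X_i$.

Under the conditions in (i), $X_1$ is isomorphic to a complemented subspace of $X_2$, say $X_2\simeq X_1\oplus Y$. Then $X_2\simeq X_1\oplus X_1\oplus Y\simeq X_1\oplus X_2$. By symmetry, $X_1\simeq X_1\oplus X_2$ as well. Under the conditions in (ii), all these isomorphisms are complete.
\end{proof}

\begin{remark}
By \cite{LMZ3}, the identity map $L^p(\M)\to L^p(\M^{op})$ is completely bounded only if $\M$ is subhomogeneous. For the factors of Theorem \ref{classification}, part (ii) decides when some other map can do better: $L^p(\M)$ is completely isomorphic to $L^p(\M^{op})$ if and only if $\M$ embeds into $\M^{op}$.
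\end{remark}

We turn to arbitrary groups. A ${\rm II}_1$ factor is strongly solid if the normalizer of every diffuse amenable subalgebra generates an amenable algebra. This holds trivially for $\R$, and it holds for the free group factors $L(\F_n)$ by the theorem of Ozawa and Popa \cite{OP}. The property passes to the opposite algebra and, by \cite{Ho}, to amplifications.

\begin{theorem}\label{amenable}
Let $1\leq p\neq2<\infty$, let $\M=\Q\rtimes\Gamma$ for an admissible action, and let $\N$ be a strongly solid ${\rm II}_1$ factor. If $L^p(\M)$ is isomorphic to a subspace of $L^p(\N)$, complemented if $p<2$, then $\Gamma$ is amenable. In particular, $L^p(\M)$ is isomorphic to $L^p(\R)$ if and only if $\Gamma$ is amenable.
\end{theorem}

\begin{proof}
Take $\theta$ and $w_g$ as above, and let $\mathcal D=\theta(\Q)'\cap\widetilde\N$. We have $w_h\mathcal Dw_g=\mathcal Dw_{hg}$, so the span of the spaces $\mathcal Dw_g$ is a $*$-algebra. Its weak closure $\N_0$ is generated by unitaries which normalize $\theta(\Q)$. Hence $\N_0$ is amenable, and there is an $\N_0$-central state $\phi$ on $B(L^2(\N_0))$.

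By \eqref{outer}, the spaces $\mathcal Dw_g$ are mutually orthogonal in $L^2(\N_0)$. The projections $P_g$ onto their closures thus add up to $1$, and $w_hP_gw_h^*=P_{hg}$. So $E\mapsto\phi(\sum_{g\in E}P_g)$, $E\subset\Gamma$, is a left invariant mean on $\Gamma$.

Conversely, if $\Gamma$ is amenable then $\M\simeq\R$ by Connes' theorem \cite{C}.
\end{proof}

Theorem \ref{amenable} applies to every ${\rm II}_1$ factor which contains such an $\M$ with $\Gamma$ non amenable, since $L^p(\M)$ is complemented in its $L^p$-space. For instance, the $L^p$-spaces of the group factors of $\mathbb Z\wr\F_2$ and of $SL_3(\mathbb Z)\supset\mathbb Z^2\rtimes\F_2$ are isomorphic neither to $L^p(\R)$ nor to $L^p(L(\F_n))$.

The following example produces continuum many isomorphism classes.

\begin{example}\label{continuum}
Fix a finite index free subgroup $\F_2\subset SL_2(\mathbb Z)$. For irrational $\gamma\in(0,1)$, consider the $SL_2(\mathbb Z)$-invariant cocycle $c_\gamma(v,w)=\exp(i\pi\gamma\det(v,w))$ on $\mathbb Z^2$. These cocycles are pairwise non cohomologous. The twisted group algebra $L_{c_\gamma}(\mathbb Z^2)$ is isomorphic to $\R$, and $\F_2$ acts on it by permuting the canonical unitaries. This action is outer. Indeed, if $b$ implements the automorphism given by $g\neq1$, the moduli of its Fourier coefficients are invariant under translation by the infinite group $(g-1)\mathbb Z^2$, so $b=0$. Hence
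$$
\M_\gamma=L_{c_\gamma}(\mathbb Z^2)\rtimes\F_2
$$
comes from an admissible action.

Nicoara, Popa and Sasyk \cite{NPS} proved that a given ${\rm II}_1$ factor with separable predual contains a copy of $\M_\gamma$ for at most countably many $\gamma$. Every amplification of $\N$ embeds into $\N\overline\otimes\R$, and likewise for $\N^{op}$. Theorem \ref{main} therefore gives the following. \emph{For every ${\rm II}_1$ factor $\N$ with separable predual and every $1\leq p\neq2<\infty$, there are at most countably many $\gamma$ such that $L^p(\M_\gamma)$ is isomorphic to a subspace of $L^p(\N)$, complemented if $p<2$.}

Taking $\N=\M_{\gamma'}$, we see that the spaces $L^p(\M_\gamma)$ fall into continuum many isomorphism classes. For $p=1$ this gives continuum many pairwise non isomorphic preduals of ${\rm II}_1$ factors. For $p>2$ it also shows that no separable ${\rm II}_1$ factor has an $L^p$-space containing those of all the others.
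\end{example}

\begin{remark}
Regularity of $\Q$ is what allows properties (i) and (ii) of Proposition \ref{kernel} to hold together. Our results therefore give no obstruction to embedding the $L^p$-space of a free group factor, and we do not decide whether $L^p(L(\F_2))$ is isomorphic to $L^p(\R)$. We also do not know whether complementation can be dispensed with when $p<2$, nor whether Theorem \ref{main} holds for all acting groups.
\end{remark}

\end{document}
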